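\documentclass[a4paper,12pt]{article}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\vv}{\varphi}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{ip}[thm]{Inverse Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large\bf Inverse problem for the non-self-adjoint Sturm-Liouville \\[0.2cm] operator with a measurable impedance}
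\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

{\bf Abstract.} We study the inverse spectral problem for the equation $-(\ga y')' = \la \ga y$ with a complex-valued impedance $\ga$ that has no smoothness at all. It is only assumed that $\ga$ and $1/\ga$ are integrable and that the values of $\ga$ lie in a sector of opening less than $\pi$. We prove that the Weyl function determines $\ga$, that two spectra determine it up to a constant factor, and that the local Borg-Marchenko theorem holds. The restriction on the opening is sharp. For positive $\ga$, uniqueness rests on de Branges' ordering theorem, which is unavailable in the complex case. We replace it by an ordering property for logarithms of solutions, proved by means of potential theory. As applications, we obtain conditional uniform stability, and uniqueness in Calder\'on's problem for bounded measurable radial complex admittivities in every dimension.

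\section{Introduction} \label{sec:intr}

We consider the Sturm-Liouville equation in impedance form
\begin{equation} \label{eqv}
-(\ga(x) y')' = \la \ga(x) y, \quad x \in (0, L),
\end{equation}
with one of the boundary conditions
\begin{equation} \label{bc}
y(L) = 0 \qquad \text{or} \qquad (\ga y')(L) = 0.
\end{equation}
The impedance $\ga$ is complex-valued, $\ga$ and $1/\ga$ are integrable, and $y$ and $\ga y'$ are absolutely continuous on $[0,L]$. Our subject is the recovery of $\ga$ from the Weyl function or from two spectra. We show that uniqueness requires neither self-adjointness nor smoothness.

The uniqueness theorems of Borg \cite{Borg46} and Marchenko (see \cite{Mar11}) concern the equation $-y'' + q y = \la y$ with a real potential. For complex potentials, the theory has been developed in \cite{FY01, BPW02, But07, AHM08}, and Bondarenko \cite{Bond24} has proved uniform stability of the inverse problem. This setting is a special case of \eqref{eqv}. Indeed, let $y_0$ be the solution for $\la = -k^2$ that satisfies the Robin condition at the right end and equals $1$ there. If $k > 0$ is large, then $\arg y_0$ is uniformly small, and division by $y_0$ leads to \eqref{eqv}--\eqref{bc} with $\ga = y_0^2$ and a shifted spectral parameter. The potentials $q \in L_2$ of \cite{Bond24} correspond to $\ga \in W_2^2$, and the distribution potentials of \cite{AHM08} to $\ga \in W_2^1$.

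The proofs in those works rely on asymptotic formulas that describe the solutions for $\la = -\rho^2$ up to a bounded factor. Such formulas remain available for impedances of bounded variation \cite{And88} and for piecewise constant complex weights \cite{Yur24}. For a measurable $\ga$, however, the logarithm of a solution is known only up to an error $o(\rho)$. The usual argument, which shows that a certain entire function is bounded, then shows only that it has zero exponential type.

For $\ga > 0$, this difficulty is resolved by the Krein-de Branges theory. Uniqueness for real measurable coefficients was proved by Bennewitz \cite{Ben03} and by Eckhardt, Gesztesy, Nichols, and Teschl \cite{EGNT13}. Local uniqueness theorems, which originate from \cite{Sim99, GS00, Ben01}, were extended to canonical systems in \cite{LW11}. This theory depends on de Branges' ordering theorem \cite[Theorem 35]{dB68} for spaces of entire functions contained in one space $L_2(d\mu)$, so it needs a positive spectral measure. To the best of our knowledge, the case of a coefficient that is both complex-valued and merely measurable has remained open. The present paper settles it.

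This case arises in electrical impedance tomography, where the admittivity of a lossy medium is complex and has no reason to be smooth. For real conductivities, Calder\'on's problem in the plane was solved in the class $L_\infty$ in \cite{AP06}, while a counterexample in three dimensions has been announced in \cite{OAI26}. Rough real coefficients depending on one variable were treated in \cite{Syl92, DKN18}. The published global uniqueness theorems for general complex admittivities assume some smoothness (see \cite{Fra00, LTV17}). We remove this assumption for radial admittivities.

As in the method of spectral mappings \cite{FY01} and in \cite{Ben01}, we begin with an entire matrix function that maps the solutions of one equation to those of another. We compare the first equation at a point $x$ with the second one at a point $t < x$. At very high frequencies, the growing solution of the first equation is the larger one. Our central result, Proposition~\ref{prop:order}, says that it cannot be much smaller at any intermediate frequency. This is the substitute for de Branges' theorem. The proof uses two classical tools of the theory of entire functions: limits of rescaled subharmonic functions (see \cite{Az09}) and a variant of Carleman's formula (see \cite{Lev96}).

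The main results are stated in Section~\ref{sec:main}. Section~\ref{sec:est} collects estimates of solutions. In Section~\ref{sec:P}, we introduce the matrix of spectral mappings and formulate the ordering property, which is proved in Sections~\ref{sec:resc} and~\ref{sec:order}. Uniqueness and stability are deduced in Section~\ref{sec:uniq}, and Calder\'on's problem is treated in Section~\ref{sec:cald}.

The following \textbf{notations} are used:
\begin{itemize}
\item $\la = -\rho^2$. A prime means differentiation in $x$, and a dot, in $\rho$.
\item $|Y|$ is the Euclidean norm of a vector $Y = (y_1, y_2)^T$, $\| \cdot \|$ is the corresponding matrix norm, and $|J|$ is the measure of a set $J$. Note that $\| p^{-1} \| = \| p \|$ for $p \in SL_2(\mathbb C)$.
\item A tilde marks the objects related to a second impedance $\tilde \ga$ on $(0, \tilde L)$.
\item $C$ and $c$ stand for various positive constants. They may depend on $\ga$, $\tilde \ga$, and the parameter $\Lambda$ introduced below, but not on $\rho$ or on the index $j$ of a sequence.
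\end{itemize}

\section{Main results} \label{sec:main}

Let $\mathcal A(L)$ be the class of functions $\ga$ such that $\ga, 1/\ga \in L_1(0,L)$ and $\ga(x) \in \Gamma$ a.e., where $\Gamma$ is a closed sector with vertex $0$ and opening $2\be < \pi$. The sector may depend on $\ga$. In particular, $\mathcal A(L)$ contains every bounded measurable function with $\Re \ga \ge c > 0$.

The \textit{Weyl function} is $M(\la) := (\ga y')(0)/y(0)$, where $y$ is a non-trivial solution of \eqref{eqv}--\eqref{bc}. It is meromorphic and has no poles on $(-\infty, 0)$ (see Section~\ref{sec:est}). Multiplying $\ga$ by a constant multiplies $M$ by the same constant.

\begin{ip}
Given $M(\la)$, find $L$ and $\ga \in \mathcal A(L)$.
\end{ip}

Our principal result is the local uniqueness theorem for this problem.

\begin{thm} \label{thm:loc}
Let $\ga \in \mathcal A(L)$, $\tilde \ga \in \mathcal A(\tilde L)$, and $0 < x_0 \le \min\{L, \tilde L\}$. Then $\ga = \tilde \ga$ a.e.\ on $(0, x_0)$ if and only if
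\begin{equation} \label{close}
\limsup_{\rho \to +\infty} \frac{1}{\rho} \log \bigl| M(-\rho^2) - \tilde M(-\rho^2) \bigr| \le -2 x_0.
\end{equation}
\end{thm}

The \textit{two spectra} of $\ga$ are the eigenvalues of \eqref{eqv}--\eqref{bc} under the additional conditions $y(0) = 0$ and $(\ga y')(0) = 0$, respectively. They are counted with their multiplicities as zeros of the characteristic functions. No restrictions on the multiplicities are imposed.

\begin{thm} \label{thm:glob}
Let $\ga \in \mathcal A(L)$ and $\tilde \ga \in \mathcal A(\tilde L)$. If $M \equiv \tilde M$, then $L = \tilde L$ and $\ga = \tilde \ga$ a.e. If the two spectra of $\ga$ coincide with those of $\tilde \ga$, then $L = \tilde L$ and $\tilde \ga/\ga$ is constant a.e.
\end{thm}

The opening $\pi$ is not admissible, as the well-known cancellation of complementary layers shows.

\begin{example}
For $a > 0$, put $\ga = ia$ on $(0,1)$, $\ga = -ia$ on $(1,2)$, and $\ga = 1$ on $(2,3)$. Then $\Re \ga \ge 0$, and $\ga^{\pm 1}$ are bounded. Every solution has the same values of $y$ and $\ga y'$ at $x = 0$ and at $x = 2$. Hence $M(\la)$ does not depend on $a$.
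\end{example}

\begin{remark}
The equation $-(p y')' = \la w y$ with $w/p > 0$ is reduced to \eqref{eqv} by the real change of variable $x \mapsto \int_0^x \sqrt{w/p}$. If $w/p$ is allowed to be complex, then uniqueness up to real changes of variable fails even for smooth coefficients. Indeed, take $1/p = w = z'(x)$, where $z(x)$ is any smooth curve from $0$ to $L$ with $\Re z' > 0$. The solutions are $e^{\pm \rho z(x)}$, so $M(\la)$ does not depend on the curve.
\end{remark}

Next, we turn to conditional uniform stability. Fix $L$, a sector $\Gamma$ as above, one of the conditions \eqref{bc}, and $\la_1 < \la_2 < 0$.

\begin{thm} \label{thm:stab}
Let $\mathcal Q \subset \mathcal A(L)$ be a set of functions with values in $\Gamma$ such that the pairs $(\ga, 1/\ga)$, $\ga \in \mathcal Q$, form a compact subset of $L_1 \times L_1$. Then there is a non-decreasing function $\varpi$ with $\varpi(+0) = 0$ such that
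$$
\| \ga - \tilde \ga \|_{L_1} \le \varpi \Bigl( \max_{\la_1 \le \la \le \la_2} |M(\la) - \tilde M(\la)| \Bigr), \quad \ga, \tilde \ga \in \mathcal Q.
$$
\end{thm}

For instance, the a priori bounds $Q^{-1} \le |\ga| \le Q$ and $\| \ga \|_{W_1^s} \le Q$ suffice for any $s \in (0,1)$. Our proof does not provide an explicit modulus $\varpi$. The first bound alone is not enough. For $\ga_j = 1 + \frac{1}{2} e^{ijx}$, both $\ga_j$ and $1/\ga_j$ tend to $1$ weakly, so the Weyl functions converge on $[\la_1, \la_2]$ to that of $\ga \equiv 1$, although $|\ga_j - 1| \equiv \frac{1}{2}$.

Finally, let $\mathbb B$ be the unit ball of $\mathbb R^d$, $d \ge 2$. For $\sigma \in L_\infty(\mathbb B)$ with $\Re \sigma \ge c > 0$, denote by $\mathcal N_\sigma$ the Dirichlet-to-Neumann map of the equation $\operatorname{div}(\sigma \nabla U) = 0$ in $\mathbb B$.

\begin{thm} \label{thm:cald}
If two such admittivities $\sigma$, $\tilde \sigma$ are radial and $\mathcal N_\sigma = \mathcal N_{\tilde \sigma}$, then $\sigma = \tilde \sigma$ a.e. It suffices that the two maps agree on the spherical harmonics whose degrees form a set of positive density.
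\end{thm}

\section{Estimates of solutions} \label{sec:est}

In this section, we study the solutions in a sector around the positive $\rho$-axis. For $Y = (y, \ga y'/\rho)^T$, equation \eqref{eqv} becomes
\begin{equation} \label{sys}
Y' = \rho A(x) Y, \qquad A = \begin{bmatrix} 0 & 1/\ga \\ \ga & 0 \end{bmatrix}.
\end{equation}
Let $T(x, \rho) \in SL_2(\mathbb C)$ be the fundamental matrix of \eqref{sys} with $T(0, \rho) = I$. It is entire in $\rho$, $T(x,0) = I$, and $\log \| T \| \le |\rho| \int_0^x \| A \|$. Changing the sign of $\rho$ conjugates $T$ by $\operatorname{diag}(1,-1)$.

Put
$$
\theta := \tfrac{1}{5} \left( \tfrac{\pi}{2} - \be \right), \qquad S_i := \{ \rho \ne 0 \colon |\arg \rho| \le i \theta \}, \quad i = 1, 2, 3, 4.
$$
Let $K$ be the closed sector with the same axis as $\Gamma$ and with the opening $2(\be + 4\theta) < \pi$. There is no cancellation in $K$:
\begin{equation} \label{nocanc}
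|z + z_1| \ge c(|z| + |z_1|), \quad z, z_1 \in K,
\end{equation}
and the same holds for integrals of $K$-valued functions. For $\rho \in S_4$, every solution of \eqref{sys} satisfies
\begin{equation} \label{energy}
(\bar y_1 y_2)' = \rho \ga |y_1|^2 + \bar \rho \ga |\ga|^{-2} |y_2|^2 \in K.
\end{equation}

Let $\psi$ be a non-trivial solution of \eqref{sys} corresponding to \eqref{bc}. Since $\bar \psi_1 \psi_2 = 0$ at $x = L$, the relation \eqref{energy} gives
\begin{equation} \label{defm}
m(x, \rho) := -\psi_2/\psi_1 \in K \setminus \{ 0 \}, \quad x \in [0, L), \quad \rho \in S_4.
\end{equation}
For $\rho > 0$, we even have $m \in \Gamma$. Clearly, $M(-\rho^2) = -\rho\, m(0, \rho)$. Harnack's inequality, applied to the projection of $m(0, \rho)$ onto the axis of $K$, implies
\begin{equation} \label{harn}
\rho^{-C} \le |m(0, \rho)| \le \rho^C, \quad \rho \ge 2.
\end{equation}

Now consider two impedances. Either of the two conditions in Theorem~\ref{thm:loc} implies $\Gamma \cap \tilde \Gamma \ne \{ 0 \}$. Indeed, otherwise $\ga \ne \tilde \ga$ a.e., and $|m - \tilde m| \ge c|m| \ge c\rho^{-C}$ at $x = 0$. We enlarge one of the sectors so that they have the same $\be$, and we multiply $\ga$ and $\tilde \ga$ by a common constant. Thus, we assume from now on that
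$$
1 \in \Gamma \cap \tilde \Gamma.
$$

Let $\vv(x, \rho) := T(x, \rho) (1, 1)^T$. By \eqref{energy}, for $\rho \in S_4$ we can define
$$
n(x, \rho) := \vv_2/\vv_1 \in K \setminus \{ 0 \}, \qquad g(x, \rho) := \rho \int_0^x \frac{n(\xi, \rho)}{\ga(\xi)} \, d\xi,
$$
so that $\vv_1 = e^g$. By compactness, $n$, $1/n$, and $g$ are bounded for $x \in [0,L]$ and bounded $\rho \in S_4$.

Normalize $\psi$ by $\psi_1(0) - \psi_2(0) = 1$. Then $\det(\vv, \psi) \equiv -1$, and therefore
\begin{equation} \label{psi}
\psi = \frac{e^{-g}}{n + m} \begin{bmatrix} 1 \\ -m \end{bmatrix}, \quad x \in [0, L).
\end{equation}
The function $\mu(\rho) := \psi_1(0, \rho) = (1 + m(0, \rho))^{-1}$ is analytic and bounded in $S_4$. For $\hat \mu := \tilde \mu - \mu$, we have
\begin{equation} \label{hatmu}
\tilde \psi(0) = \psi(0) + \hat \mu \, \vv(0), \qquad \det(\psi(0), \tilde \psi(0)) = \hat \mu.
\end{equation}
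In view of \eqref{harn}, the condition \eqref{close} is equivalent to
\begin{equation} \label{close2}
\limsup_{\rho \to +\infty} \rho^{-1} \log |\hat \mu(\rho)| \le -2 x_0.
\end{equation}

Put $L_0 := \min\{ L, \tilde L \}$ and $w := |\ga| + |\ga|^{-1} + |\tilde \ga| + |\tilde \ga|^{-1}$ on $(0, L_0)$, and extend $w$ by zero. For $\Lambda \ge 1$, define
$$
G_\Lambda := \Bigl\{ x \in [\Lambda^{-1}, L_0] \colon \int_{x - \ell}^{x + \ell} w \le \Lambda \ell \ \text{ for all } \ell > 0 \Bigr\}.
$$
The points of $\bigcup_\Lambda G_\Lambda$ will be called \textit{regular}. By the Hardy-Littlewood maximal theorem, almost every point of $(0, L_0)$ is regular. The next three statements also hold for $\tilde \ga$.

\begin{lem} \label{lem:n}
For $x \in G_\Lambda$ and $\rho \in S_4$, we have $c \le |n(x, \rho)| \le C$.
\end{lem}

\begin{proof}
We may assume $|\rho| \ge 1$. Put $\ell := (5 \Lambda |\rho|)^{-1}$. Gronwall's inequality gives $|\vv(\xi) - \vv(x)| \le \frac{1}{4} |\vv(x)|$ on $[x - \ell, x]$. Hence one of the components of $\vv$ has modulus at least $\frac{1}{4}|\vv(x)|$ on this whole interval. By the Cauchy-Schwarz inequality, the integrals of $|\ga|$ and $|\ga|^{-1}$ over the interval are at least $\ell/\Lambda$. So \eqref{nocanc} and \eqref{energy} yield
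$$
|\vv_1(x) \vv_2(x)| \ge c |\rho| \int_{x - \ell}^x \bigl( |\ga| |\vv_1|^2 + |\ga|^{-1} |\vv_2|^2 \bigr) \ge c |\vv(x)|^2. \qedhere
$$
\end{proof}

For an interval $J$ and $z \in \Gamma \setminus \{ 0 \}$, put $\Omega(J, z) := \int_J \bigl( |\ga/z - 1| + |z/\ga - 1| \bigr)$.

\begin{lem} \label{lem:win}
Let $J = [\xi_1, \xi_2]$. Then
\begin{equation} \label{winT}
\log \| T(\xi_2, \rho) T(\xi_1, \rho)^{-1} \| \le |J| \, |\Re \rho| + |\rho| \, \Omega(J, z) + \bigl|\log |z|\bigr|, \quad \rho \in \mathbb C.
\end{equation}
If $\xi_1, \xi_2 \in G_\Lambda \cup \{ 0 \}$, then
\begin{equation} \label{wing}
\bigl| g(\xi_2, \rho) - g(\xi_1, \rho) - \rho |J| \bigr| \le C_1 |\rho| \, \Omega(J, z) + C + \bigl|\log |z|\bigr|, \quad \rho \in S_4,
\end{equation}
where $C_1$ depends only on $\be$.
\end{lem}

\begin{proof}
Conjugation by $\operatorname{diag}(1, 1/z)$ turns $A$ into the matrix with the off-diagonal entries $z/\ga$ and $\ga/z$. We regard it as a perturbation of the Hermitian matrix with both of these entries equal to $1$. Then Gronwall's inequality gives \eqref{winT}.

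Next, the Riccati equation $n' = \rho(\ga - n^2/\ga)$ implies
$$
g' + (\log(n + z))' - \rho = \rho \, \frac{(\ga/z - 1) z + (z/\ga - 1) n}{n + z}.
$$
We integrate this over $J$ and use \eqref{nocanc}. The argument of $n + z \in K$ varies by less than $\pi$. By Lemma~\ref{lem:n}, $|n + z|$ is comparable to $1 + |z|$ at both ends of $J$. This proves \eqref{wing}.
\end{proof}

\begin{cor} \label{cor:asympt}
As $|\rho| \to \infty$, we have $\log \| T(x, \rho) \| \le x |\Re \rho| + o(|\rho|)$ in $\mathbb C$ for every $x$, and $g(x, \rho) = x \rho + o(\rho)$ in $S_4$ for every regular $x$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:win}, it suffices to find step functions $z(\xi) \in \Gamma \setminus \{ 0 \}$ with jumps at regular points that make $\int_0^x (|\ga/z - 1| + |z/\ga - 1|)$ arbitrarily small. Let $\ga_N$ have the same argument as $\ga$ and the modulus $|\ga|$ truncated to $[1/N, N]$. With $z = \ga_N$, the integral tends to zero as $N \to \infty$ by dominated convergence. For a fixed $N$, we approximate $\ga_N$ a.e.\ by step functions with values in $\{ z \in \Gamma \colon 1/N \le |z| \le N \}$ and apply dominated convergence once more.
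\end{proof}

We can now prove the easy half of Theorem~\ref{thm:loc}.

\begin{lem} \label{lem:easy}
If $\ga = \tilde \ga$ a.e.\ on $(0, x_0)$, then \eqref{close2} holds.
\end{lem}

\begin{proof}
The determinant $\det(\psi, \tilde \psi)$ is constant on $[0, x_0]$. Let $x < x_0$ be regular. By \eqref{nocanc}, \eqref{psi}, \eqref{hatmu}, and Lemma~\ref{lem:n}, we get
$$
|\hat \mu| \le |\psi(x)| \, |\tilde \psi(x)| \le C e^{-2 \Re g(x, \rho)} = e^{-2 x \rho + o(\rho)}, \quad \rho \to +\infty.
$$
It remains to let $x \to x_0$.
\end{proof}

\section{Matrix of spectral mappings} \label{sec:P}

In Sections~\ref{sec:P}--\ref{sec:order}, we assume that, for some $\kappa > 0$,
\begin{equation} \label{hyp}
|\hat \mu(\rho)| \le C e^{-\kappa \rho}, \quad \rho > 0.
\end{equation}
Introduce the functions
\begin{gather*}
P(x, t, \rho) := T(x, \rho) \tilde T(t, \rho)^{-1}, \qquad u(x, t, \rho) := \log \| P(x, t, \rho) \|, \quad \rho \in \mathbb C, \\
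F(x, t, \rho) := g(x, \rho) - \tilde g(t, \rho), \qquad h(x, t, \rho) := \Re F(x, t, \rho), \quad \rho \in S_4.
\end{gather*}
As a function of $\rho$, $u$ is non-negative, even, continuous, subharmonic, and $O(|\rho|)$.

\begin{lem} \label{lem:uh}
There exists $x_1 \in (0, L_0)$ such that, for every $\Lambda$,
\begin{equation} \label{uh}
\bigl| u(x, t, \rho) - |h(x, t, \rho)| \bigr| \le C, \quad x, t \in G_\Lambda \cap (0, x_1), \quad \rho \in S_3.
\end{equation}
\end{lem}

\begin{proof}
Since $\hat \mu$ is bounded in $S_4$, the Phragm\'en-Lindel\"of theorem and \eqref{hyp} give $|\hat \mu| \le C e^{-\kappa_1 |\rho|}$ in $S_3$, where $\kappa_1 = \kappa \sin \theta/\sin 4\theta$. Choose $x_1$ so that $\int_0^{x_1} w \le \kappa_1$. Then $\hat \mu \, \vv_1(x) \tilde \vv_1(t)$ is bounded in $S_3$ for $x, t \le x_1$.

By \eqref{hatmu}, we have $P \tilde \vv(t) = \vv(x)$ and $P \tilde \psi(t) = \psi(x) + \hat \mu \, \vv(x)$. Together with \eqref{psi}, this means that
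$$
P = V(x) \begin{bmatrix} e^F & \hat \mu \, \vv_1(x) \tilde \vv_1(t) \\ 0 & e^{-F} \end{bmatrix} \tilde V(t)^{-1}, \qquad
V := \begin{bmatrix} 1 & \frac{1}{n + m} \\ n & \frac{-m}{n + m} \end{bmatrix}.
$$
Here $\det V = \det \tilde V = -1$, and $V$, $\tilde V$ are bounded on $G_\Lambda$ by \eqref{nocanc} and Lemma~\ref{lem:n}. This implies \eqref{uh}.
\end{proof}

The next lemma transfers upper bounds from $S_1$ to the whole plane. Put $\al := \frac{\pi}{\pi - \theta} \in (1, 2)$.

\begin{lem} \label{lem:PL}
Let $v$ be an even subharmonic function in $\mathbb C$ with $v(\rho) \le O(|\rho|^\al)$ at infinity. Let $1 \le p \le \al$ and $N, r > 0$. If $v(\rho) \le N |\rho/r|^p$ for $\rho \in S_1$, $|\rho| \ge r$, then $v(\rho) \le C N (1 + |\rho|/r)^p$ in $\mathbb C$, where $C$ depends only on $\theta$.
\end{lem}

\begin{proof}
The function $v$ is subharmonic in the variable $\zeta := 1 - \rho^2/r^2$. Outside the sector $|\arg \zeta| < \pi - 2\theta$, the hypothesis gives $v \le N(1 + |\zeta|)^{p/2}$. Since $\frac{\al}{2} (\pi - 2\theta) < \frac{\pi}{2}$, the Phragm\'en-Lindel\"of theorem shows that $v \le C N (1 + \Re \zeta^{p/2})$ inside this sector.
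\end{proof}

We call a measurable set $E \subset G_\Lambda \cap (0, x_1)$ \textit{uniform} if $\ga(x) \in \Gamma$, $\tilde \ga(x) \in \tilde \Gamma$, $w(x) \le \Lambda$ on $E$, and
\begin{equation} \label{unif}
\Omega(J, \ga(x)) + \tilde \Omega(J, \tilde \ga(x)) + |J \setminus G_\Lambda| = o(\ell), \quad J = [x - \ell, x + \ell], \quad \ell \to 0,
\end{equation}
uniformly in $x \in E$. By the theorems of Lebesgue and Egorov, countably many uniform sets (with various $\Lambda$) cover almost all of $(0, x_1)$. The ordering property is as follows.

\begin{prop} \label{prop:order}
Let $E$ be a uniform set, $x, t_j \in E$, $t_j < x$, and $t_j \to x$. Then the functions $h(x, t_j, \rho)$ are bounded from below uniformly in $j$ and $\rho > 0$.
\end{prop}

In the proof, we shall move the points $x$ and $t_j$ slightly. Let $0 < \ell_j \to 0$ and $a \in \mathbb R$. By \eqref{unif}, there are points of $G_\Lambda \cap (0, x_1)$ of the form
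$$
x_j(a) = x + (a + o(1)) \ell_j, \qquad t_j(a) = t_j + (a + o(1)) \ell_j.
$$
We call any such sequences \textit{$a$-shifts at the scale $\ell_j$}. Apply Lemma~\ref{lem:win} to $\tilde \ga$ with $z = \tilde \ga(t_j)$. For any $a$-shifts and $b$-shifts, we get, uniformly in $\rho$,
\begin{align} \label{shiftT}
\log \| \tilde T(t_j(a), \rho) \tilde T(t_j(b), \rho)^{-1} \| & \le |a - b| \, \ell_j |\Re \rho| + o(\ell_j) |\rho| + O(1), \quad \rho \in \mathbb C, \\ \label{shiftg}
\tilde g(t_j(a), \rho) - \tilde g(t_j(b), \rho) & = (a - b) \ell_j \rho + o(\ell_j) |\rho| + O(1), \quad \rho \in S_4.
\end{align}
The same relations hold for $T$ and $g$ at the points $x_j(a)$, $x_j(b)$.

\section{Rescaling} \label{sec:resc}

In this section and the next one, we suppose that Proposition~\ref{prop:order} is false. Write $F_j$, $h_j$, $u_j$ for the functions $F$, $h$, $u$ at the pair $(x, t_j)$. After passing to a subsequence, $h_j(\rho_j) \to -\infty$ for some $\rho_j > 0$. The goal of this section is to describe the limits of $h_j$ under rescaling.

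Fix a number $\eta \in (0, \theta/2)$, which depends only on $\theta$ and is as small as required in Step~1 below. Put $\mathcal C := \{ z \ne 0 \colon |\arg z| < \eta \}$. By Corollary~\ref{cor:asympt} and Cauchy's estimates, $\dot F_j(\rho) \to x - t_j > 0$ as $\rho \to \infty$ in $S_2$. Hence the numbers
$$
r_j := \inf \{ r > 0 \colon \dot F_j(\rho) \in \mathcal C \ \text{ for all } \rho \in S_2, \ |\rho| > r \}
$$
are finite. Since $h_j(+0) = 0$ and $h_j$ increases on $(r_j, \infty)$, we may assume that $\rho_j \le r_j$. The functions $h_j$ are uniformly bounded on bounded sets, so $r_j \to \infty$. By the definition of $r_j$,
\begin{equation} \label{touch}
\dot F_j(\rho) \in \partial \mathcal C \quad \text{for some } \rho \in S_2 \text{ with } |\rho| = r_j.
\end{equation}

\begin{lem} \label{lem:resc}
Let $R_j \ge r_j$, and put
$$
N_j := |h_j(2R_j)| + R_j |\dot F_j(2R_j)|, \qquad \ell_j := N_j/R_j.
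$$
Then $N_j \to \infty$ and $\ell_j \to 0$. Moreover, there are numbers $\tau > 0$, $\om \in [0, \tau \tan \eta]$, a measure $\nu \ge 0$ on $(0, \infty)$ with $\int 2 \xi^{-1} d\nu(\xi) \le \om$, and a choice of the sign such that the functions
\begin{equation} \label{HB}
B(\rho) := \om \Im \rho - \int_0^\infty \log \left| \frac{\rho + i\xi}{\rho - i\xi} \right| d\nu(\xi), \qquad H(\rho) := \tau \Re \rho \pm B(\rho)
\end{equation}
have the following properties along a subsequence:
\begin{enumerate}
\item $B(\rho) \ge 0$ for $\Im \rho > 0$.
\item $N_j^{-1} h_j(R_j \rho) \to H(\rho)$ locally uniformly in the interior of $S_3$.
\item For every $b \in \mathbb R$ and any $b$-shifts at the scale $\ell_j$,
$$
N_j^{-1} u(x, t_j(b), R_j \rho) \to |H(\rho) - b \Re \rho| \quad \text{in } L_{1, loc}(\mathbb C).
$$
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Step 1: bounds.} For $\rho \in S_2$, $|\rho| > R_j$, the analytic function $\log \dot F_j$ has imaginary part less than $\eta$ in modulus. Hence its derivative is at most $C_0 \eta/|\rho|$ in modulus for $\rho \in S_1$, $|\rho| \ge 2R_j$, where $C_0$ depends only on $\theta$. We require $1 + C_0 \eta \le \al$. Integrating twice, we get $|h_j(\rho)| \le C N_j |\rho/R_j|^\al$ for such $\rho$. By Lemmas~\ref{lem:uh} and~\ref{lem:PL},
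\begin{equation} \label{ubound}
u_j(\rho) \le C (N_j + 1) (1 + |\rho|/R_j)^\al, \quad \rho \in \mathbb C.
\end{equation}
Since $u_j(\rho_j) \to \infty$ and $\rho_j \le R_j$, we conclude that $N_j \to \infty$.

Next, \eqref{wing} with $z = 1$ gives
$$
|F_j(\rho)| \le |F(x, x, \rho)| + C (x - t_j) |\rho| + C, \quad \rho \in S_4.
$$
Here $F(x, x, \rho) = o(\rho)$ by Corollary~\ref{cor:asympt}. Since $R_j \to \infty$, Cauchy's estimates show that $\ell_j \to 0$.

By \eqref{uh} and \eqref{ubound}, a subsequence of $N_j^{-1} h_j(R_j \rho)$ converges locally uniformly in the interior of $S_3$ to a harmonic function $H = O((1 + |\rho|)^\al)$. Accordingly, $\ell_j^{-1} \dot F_j(R_j \rho)$ converges to $f := 2 \, \partial H/\partial \rho$, and
\begin{equation} \label{fcone}
|H(2)| + |f(2)| = 1, \qquad f(\rho) \in \overline{\mathcal C} \ \text{ for } \rho \in S_2, \ |\rho| \ge 1.
\end{equation}

\smallskip

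\textit{Step 2: continuation of $H$ to the right half-plane.} For every rational $a$, fix $a$-shifts, with $x_j(0) = x$ and $t_j(0) = t_j$. Consider the matrices
$$
p_a := T(x_j(a), R_j \rho), \qquad q_a := \tilde T(t_j(a), R_j \rho).
$$
For any two of them, $p$ and $q$, the function $N_j^{-1} \log \| p q^{-1} \|$ is non-negative, even, and subharmonic in $\rho$. It is locally bounded uniformly in $j$ by \eqref{shiftT} and \eqref{ubound}. By the compactness theorem for subharmonic functions \cite[Theorem 3.2.12]{Hor94} and a diagonal argument, we may assume that all these functions converge in $L_{1, loc}$ and a.e. The limits $D(p, q)$ are even subharmonic functions of growth $O(|\rho|^\al)$.

The relations \eqref{uh} and \eqref{shiftg} give
\begin{equation} \label{Dpq}
D(p_a, q_b) = |H + (a - b) \Re \rho| \quad \text{in the interior of } S_3.
\end{equation}
Hence, by Lemma~\ref{lem:PL},
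\begin{equation} \label{Daa}
D(p_a, q_a) \le C (1 + |\rho|)^\al \quad \text{in } \mathbb C, \text{ with } C \text{ independent of } a.
\end{equation}
Furthermore, $D(p_a, p_b) \le |a - b| \, |\Re \rho|$ by \eqref{shiftT}. In the interior of $S_3$, equality holds by \eqref{shiftg} and Lemma~\ref{lem:n}, because $p_a p_b^{-1}$ maps $\vv(x_j(b))$ to $\vv(x_j(a))$. The same applies to $q_a$, $q_b$. The maximum principle now shows that
\begin{equation} \label{geod}
D(p_a, p_b) = D(q_a, q_b) = |a - b| \Re \rho \quad \text{for all } \rho \text{ with } \Re \rho > 0.
\end{equation}

The number $2 \log \| p q^{-1} \|$ is the distance between the images of $p^{-1}$ and $q^{-1}$ in the hyperbolic space $SL_2(\mathbb C)/SU(2)$. This distance satisfies Gromov's four-point inequality up to an absolute additive constant (see \cite[Chapter III.H.1]{BH99}). Since $N_j \to \infty$, for a.e.\ $\rho$ the limit $D$ is a pseudometric such that
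\begin{equation} \label{four}
D(p, q) + D(p^*, q^*) \le \max\{ D(p, p^*) + D(q, q^*), \ D(p, q^*) + D(q, p^*) \}
\end{equation}
for any four of our points. In particular, the products $(p \,|\, q) := \frac{1}{2} \bigl( D(p_0, p) + D(p_0, q) - D(p, q) \bigr) \ge 0$ satisfy $(p \,|\, q) \ge \min\{ (p \,|\, p^*), (p^* \,|\, q) \}$.

For $\Re \rho > 0$, define
$$
H_\pm := \lim_{a \to +\infty} \bigl( D(p_0, q_{\mp a}) - a \Re \rho \bigr).
$$
By the triangle inequality and \eqref{geod}, these limits are decreasing and locally bounded, so $H_\pm$ are subharmonic. By \eqref{Dpq}, $H_\pm = \pm H$ in the interior of $S_3$.

Fix $\rho$ with $\Re \rho > 0$ for which \eqref{four} holds. For large $a$, \eqref{Daa} and \eqref{geod} give
$$
(p_{\pm a} \,|\, q_{\pm a}) \ge a \Re \rho - D(p_{\pm a}, q_{\pm a}) > 0, \qquad (p_a \,|\, p_{-a}) = 0.
$$
Applying the inequality for the products along the chain $p_a, q_a, q_{-a}, p_{-a}$, we get $(q_a \,|\, q_{-a}) = 0$. This means that $H_+ + H_- = 0$. Since this holds a.e., $H_+$ is harmonic in the right half-plane. It continues $H$, and we keep the notation $H$ for it.

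The triangle inequality gives $D(p_0, q_b) \ge \max\{ H_+ - b \Re \rho, \, H_- + b \Re \rho \}$. The opposite inequality follows from \eqref{four} for the points $p_0, q_b, q_{-a}, q_a$ as $a \to +\infty$. Thus, the limit $U_b$ of $N_j^{-1} u(x, t_j(b), R_j \rho)$ is an even subharmonic function with
\begin{equation} \label{Ub}
U_b(\rho) = |H(\rho) - b \Re \rho|, \quad \Re \rho > 0.
\end{equation}
By \eqref{shiftT}, this conclusion extends to all real $b$ and arbitrary $b$-shifts.

\smallskip

\textit{Step 3: the symmetric part of $H$.} Since $|H| = U_0$ is bounded on bounded sets, $H$ has non-tangential boundary values $H(i\xi)$ for a.e.\ real $\xi$. A locally bounded subharmonic function belongs to $W^1_{2, loc}$. So the traces of $U_0$ on the two sides of the imaginary axis coincide, that is, $|H(i\xi)| = |H(-i\xi)|$ a.e.

We claim that $H(i\xi) = H(-i\xi) = H_0 \ne 0$ is impossible. Take $b = H_0/\eps$ and consider $U_b$ in the rectangle $|\Re \rho| \le \eps$, $|\Im \rho - \xi| \le k\eps$. There $U_b \le C$, with $C$ independent of $k$ and $\eps$ as long as $k \eps \le 1$. For a fixed $k$, the function $U_b$ tends to zero uniformly on the two vertical sides as $\eps \to 0$. On the other hand, $U_b(i\xi) \ge |H_0|$ by upper semicontinuity. Hence $|H_0|$ does not exceed $C$ times the harmonic measure of the horizontal sides at the center. This is false for large $k$.

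Therefore, $H(\rho) + H(\bar \rho)$ has zero boundary values a.e. Being bounded on bounded sets, it extends by odd reflection to a harmonic function in $\mathbb C$. Its growth is $O(|\rho|^\al)$ with $\al < 2$, so it equals $2\tau \Re \rho$ for some real $\tau$. Put $H_1 := H - \tau \Re \rho$, so that $H_1(\bar \rho) = -H_1(\rho)$.

We have $\Re f(\rho) + \Re f(\bar \rho) = 2\tau$. Together with \eqref{fcone}, this shows that $|f| \le C\tau$ for $\rho \in S_2$, $|\rho| \ge 1$, and that $\tau > 0$. In particular, $H_1 = O(|\rho|)$ at infinity in $S_1$. By Lemma~\ref{lem:PL}, $U_\tau \le C(1 + |\rho|)$ in $\mathbb C$.

\smallskip

\textit{Step 4: the antisymmetric part of $H$.} Extend $H_1$ from the first quadrant to the upper half-plane by $H_1(-\bar \rho) := H_1(\rho)$. Then $|H_1| = U_\tau$ a.e., so $H_1 \in W^1_{2, loc}$ and $|H_1|$ is subharmonic. Let $H_1^\pm := \max\{ \pm H_1, 0 \}$. Test the inequality $\Delta |H_1| \ge 0$ with $\zeta \min\{ H_1^\pm/\eps, 1 \}$, where $\zeta \ge 0$ is smooth and compactly supported. We get
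$$
\int \min\{ H_1^\pm/\eps, 1 \} \, \nabla H_1^\pm \cdot \nabla \zeta \le 0.
$$
Letting $\eps \to 0$, we see that both functions $H_1^\pm$ are subharmonic.

They vanish on $\mathbb R \setminus \{ 0 \}$ and are $O(1 + |\rho|)$. By the Phragm\'en-Lindel\"of theorem, $H_1^\pm \le \om_\pm \Im \rho$, and we take the least possible constants $\om_\pm \ge 0$. A non-negative harmonic minorant of $\om_\pm \Im \rho - H_1^\pm$ is a multiple of $\Im \rho$, so it vanishes by the minimality of $\om_\pm$. By the Riesz decomposition theorem, both functions $\om_\pm \Im \rho - H_1^\pm$ are Green potentials in the upper half-plane. Their sum is at least $\min\{ \om_+, \om_- \} \Im \rho$, because $H_1^+ H_1^- = 0$. A potential has no positive harmonic minorant, so $\om_+ = 0$ or $\om_- = 0$.

Thus, $H_1 = \pm B$, where $B \ge 0$ is the difference of $\om \Im \rho$ and a Green potential. Since $B$ is harmonic off the imaginary axis, it has the form \eqref{HB}. Letting $\rho \to 0$ along a ray in the inequality $B \ge 0$, we get $\int 2\xi^{-1} d\nu \le \om$ by Fatou's lemma. Differentiation of \eqref{HB} gives
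\begin{equation} \label{fW}
f(\rho) = \tau \mp i (\om - W(\rho)), \qquad W(\rho) := \int_0^\infty \frac{2\xi \, d\nu(\xi)}{\xi^2 + \rho^2}.
\end{equation}
Since $W(\rho) \to 0$ as $\rho \to +\infty$, \eqref{fcone} implies $\om \le \tau \tan \eta$. Finally, the function $H$ given by \eqref{HB} is odd in $\mathbb C$, so \eqref{Ub} holds a.e.\ in the whole plane.
\end{proof}

\begin{lem} \label{lem:first}
For $R_j = r_j$, we have $\nu = 0$ and $\om = \tau \tan \eta$ in Lemma~\ref{lem:resc}.
\end{lem}

\begin{proof}
By \eqref{touch}, $f(\rho) \in \partial \mathcal C$ for some $\rho \in S_2$ with $|\rho| = 1$. Suppose that $\nu \ne 0$. In $S_2$, we then have $0 < \Re W \le \om$ and $|\Im W| \le \tan 4\theta \cdot \Re W$. Since $4\theta + \eta < \frac{\pi}{2}$, \eqref{fW} gives
$$
|\Im f| = \om - \Re W < (\tau - \tan 4\theta \cdot \Re W) \tan \eta \le \Re f \cdot \tan \eta.
$$
So $f \in \mathcal C$ throughout $S_2$, which is a contradiction. Hence $\nu = 0$, and the constant $f = \tau \mp i\om$ lies on $\partial \mathcal C$.
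\end{proof}

\section{Proof of the ordering property} \label{sec:order}

By Lemma~\ref{lem:first}, $\dot F_j$ is close to a non-real constant on $\partial \mathcal C$ near $|\rho| = r_j$. In this section, we show that it cannot return from there to its real limit $x - t_j$ while staying inside $\mathcal C$.

Complex conjugation of both $\ga$ and $\tilde \ga$ replaces $h_j(\rho)$ by $h_j(\bar \rho)$. So we may assume that the sign in \eqref{HB} is plus for $R_j = r_j$. Let $\tau$, $\om$, $\ell_j$ correspond to this choice of $R_j$. Put $\de_j := \om \ell_j$ and take $\tau$-shifts
$$
t_j^* := t_j(\tau) = t_j + (\cot \eta + o(1)) \de_j.
$$
Define
$$
k_j(\rho) := \de_j^{-1} h(x, t_j^*, \rho), \qquad v_j(\rho) := \de_j^{-1} u(x, t_j^*, \rho).
$$
Note that $\de_j^{-1} = o(r_j)$, since $N_j \to \infty$. By \eqref{shiftg} and \eqref{uh},
\begin{equation} \label{kj}
k_j = \de_j^{-1} h_j - \cot \eta \cdot \Re \rho + o(1)|\rho| + O(\de_j^{-1}), \qquad v_j = |k_j| + O(\de_j^{-1}), \quad \rho \in S_3.
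\end{equation}
Lemmas~\ref{lem:resc} and~\ref{lem:first} give
\begin{equation} \label{init}
r_j^{-1} k_j(r_j \rho) \to \Im \rho, \qquad r_j^{-1} v_j(r_j \rho) \to |\Im \rho|,
\end{equation}
locally uniformly in the interior of $S_3$ and in $L_{1, loc}(\mathbb C)$, respectively.

Put $\eps := \frac{1}{8} \sin \theta$. Let $R_j$ now be the least $r \ge r_j$ such that
$$
\max_{\rho \in S_2, \, |\rho| = r} |k_j(\rho) - \Im \rho| \ge \eps r.
$$
Such an $r$ exists. Indeed, for a fixed $j$, Corollary~\ref{cor:asympt} gives $k_j = \mathrm{const} \cdot \Re \rho + o(|\rho|)$, and it suffices to compare the values at $\rho$ and $\bar \rho$. By \eqref{init}, $R_j/r_j \to \infty$. For large $j$, we thus have
\begin{equation} \label{exit}
|k_j(\rho) - \Im \rho| \le \eps |\rho|, \quad \rho \in S_2, \quad r_j \le |\rho| \le R_j,
\end{equation}
with equality at some point with $|\rho| = R_j$.

Extend $k_j$ to $-S_2$ as an odd function. Choose a smooth function $\chi \colon [0, \pi] \to [0,1]$, symmetric about $\pi/2$, that vanishes on $[0, \theta]$ and equals $1$ on $[2\theta, \pi/2]$. For $\rho = r e^{i\vt}$, $0 \le \vt \le \pi$, and for $\vt_0 = \pm \theta/2$, define
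$$
Z_j := \chi(\vt) v_j + (1 - \chi(\vt)) k_j, \qquad
I_j(r) := \frac{1}{r} \int_0^\pi Z_j(r e^{i\vt}) \sin(\vt + \vt_0) \, d\vt.
$$

\begin{lem} \label{lem:mono}
$I_j(r) \ge \frac{\pi}{2} \cos \vt_0 - o(1)$ uniformly for $2r_j \le r < R_j$.
\end{lem}

\begin{proof}
Extend $Z_j$ to the lower half-plane as an odd function. It is harmonic in the interior of $\pm S_1$. The integrand in $I_j$ is $\pi$-periodic, so we may integrate over $(-\vt_0, \pi - \vt_0)$.

We use the coordinates $s = \log r \in (\log r_j, \log R_j)$ and $\vt \in (-\vt_0, \pi - \vt_0)$. In the sense of distributions,
$$
\Delta Z_j = \chi \Delta v_j + 2 \chi_\vt \, \partial_\vt (v_j - k_j) + \chi_{\vt\vt} (v_j - k_j).
$$
The first term is non-negative. On the support of $\chi_\vt$, we have $k_j > 0$ by \eqref{exit}, so $|v_j - k_j| \le C/\de_j$ there by \eqref{kj}.

Apply Green's formula to $Z_j$ and $\Psi := \zeta(s) \sin(\vt + \vt_0)$, where $\zeta \ge 0$ is a test function. The boundary terms cancel, because $\Psi = 0$ on both edges of the strip and $Z_j$ is odd. Moving the derivative $\partial_\vt$ off $v_j - k_j$, we obtain
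$$
\int r I_j \, (\zeta_{ss} - \zeta) \, ds = \iint Z_j \Delta \Psi \, ds \, d\vt \ge -\frac{C}{\de_j} \int \zeta \, ds.
$$
Hence $J_j := I_j - C/(\de_j r)$ satisfies $\partial_s^2 J_j + 2 \partial_s J_j \ge 0$. This means that $J_j$ is a convex function of the variable $z := (r_j/r)^2 \in (r_j^2/R_j^2, 1)$.

By \eqref{init}, these convex functions tend to the constant $\frac{\pi}{2} \cos \vt_0$ in $L_{1, loc}(0,1)$, and hence locally uniformly. For $z \le \frac{1}{4}$, convexity gives
$$
J_j|_z \ge J_j|_{1/2} - 2 \bigl| J_j|_{3/4} - J_j|_{1/2} \bigr| = \tfrac{\pi}{2} \cos \vt_0 - o(1).
$$
Since $I_j \ge J_j$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:order}]
Apply Lemma~\ref{lem:resc} to the new sequence $R_j$, and denote the corresponding scale by $\ell_j^*$. Then $h_j(R_j)/(R_j \ell_j^*)$ has a positive limit. By \eqref{kj} and \eqref{exit}, the ratio $h_j(R_j)/(R_j \de_j)$ differs from $\cot \eta$ by at most $\eps + o(1)$. So we may assume that $\de_j/\ell_j^*$ has a finite positive limit. In particular, the points $t_j^*$ are shifts at the scale $\ell_j^*$.

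Multiplying the limit function of Lemma~\ref{lem:resc} by $\lim \ell_j^*/\de_j$ and using \eqref{kj}, we get
$$
R_j^{-1} k_j(R_j \rho) \to k(\rho) := \tau_1 \Re \rho \pm B(\rho), \qquad R_j^{-1} v_j(R_j \rho) \to |k(\rho)|,
$$
in the same senses as in \eqref{init}. Here $B$ has the form \eqref{HB} with some new $\om$ and $\nu$, $B \ge 0$ in the upper half-plane, and
\begin{equation} \label{upper}
\om \le (\tau_1 + \cot \eta) \tan \eta = 1 + \tau_1 \tan \eta.
\end{equation}
By \eqref{exit}, $|k - \Im \rho| \le \eps |\rho|$ for $\rho \in S_2$, $|\rho| \le 1$, with equality at some point of the unit circle. Taking $\rho = 1$, we get $|\tau_1| \le \eps$. Taking $\rho = e^{i\theta}$, we see that the sign in $k$ is plus and $\om \ge \frac{1}{2}$.

On the support of $\chi$, we therefore have $|\tau_1 \Re \rho| \le \frac{\om}{4} \Im \rho$, and so $|k| \le \tau_1 \Re \rho + \max\{ B, \frac{\om}{2} \Im \rho \}$. Thus, the limit of $R_j^{-1} Z_j(R_j \rho)$ in the upper half-plane satisfies
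$$
\chi |k| + (1 - \chi) k \le \tau_1 \Re \rho + B_1, \qquad B_1 := \chi \max\{ B, \tfrac{\om}{2} \Im \rho \} + (1 - \chi) B.
$$
Equality holds where $\chi = 0$, in particular wherever $\sin(\vt + \vt_0) < 0$. The function $B_1$ is symmetric about the imaginary axis. Passing to the limit in Lemma~\ref{lem:mono}, we obtain, for a.e.\ $r \in (0,1)$,
$$
\frac{\pi}{2} \cos \vt_0 \le \frac{\pi}{2} \tau_1 \sin \vt_0 + \frac{\cos \vt_0}{r} \int_0^\pi B_1(r e^{i\vt}) \sin \vt \, d\vt.
$$
Moreover, $B_1 \le \om \Im \rho$, and this inequality is strict in the open upper half-plane if $\nu \ne 0$. Using both signs of $\vt_0$, we conclude that
$$
\om \ge 1 + |\tau_1| \tan(\theta/2),
$$
with strict inequality if $\nu \ne 0$. Since $\eta < \theta/2$, comparison with \eqref{upper} gives $\tau_1 = 0$, $\om = 1$, and $\nu = 0$. Hence $k \equiv \Im \rho$. But $|k - \Im \rho| = \eps$ at a point of the unit circle. This contradiction proves the proposition.
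\end{proof}

\section{Uniqueness and uniform stability} \label{sec:uniq}

In this section, we deduce Theorems~\ref{thm:loc}, \ref{thm:glob}, and~\ref{thm:stab} from the ordering property.

\begin{lem} \label{lem:near0}
The estimate \eqref{hyp} implies that $\ga = \tilde \ga$ a.e.\ on $(0, x_1)$.
\end{lem}

\begin{proof}
Almost every $x \in (0, x_1)$ belongs to a uniform set $E$ and is a density point of $E$. Fix such an $x$ and choose $t_j \in E$ with $t_j \uparrow x$. Proposition~\ref{prop:order} and the continuity of $\tilde g$ give $h(x, x, \rho) \ge -C$ for $\rho > 0$. Our assumptions are symmetric in $\ga$ and $\tilde \ga$, and interchanging them changes the sign of $h(x, x, \rho)$. Hence $|h(x, x, \rho)| \le C$ for $\rho > 0$. By \eqref{uh} and evenness, $P(x, x, \rho)$ is bounded on the real axis.

By Corollary~\ref{cor:asympt} and \eqref{uh}, $u(x, x, \rho) = o(|\rho|)$ in $S_1$. Lemma~\ref{lem:PL} with $p = 1$ shows that $P(x, x, \cdot)$ has zero exponential type. An entire function of zero exponential type that is bounded on a line is constant. So $P(x, x, \rho) \equiv P(x, x, 0) = I$, that is, $T(x, \rho) \equiv \tilde T(x, \rho)$. Differentiating at $\rho = 0$, we get $\int_0^x \ga = \int_0^x \tilde \ga$. This holds for a.e.\ $x \in (0, x_1)$, which proves the lemma.
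\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
One implication is Lemma~\ref{lem:easy}. Conversely, assume \eqref{close2}. Let $x_*$ be the largest number in $[0, x_0]$ such that $\ga = \tilde \ga$ a.e.\ on $(0, x_*)$, and suppose that $x_* < x_0$.

Consider the two problems on $(x_*, L)$ and $(x_*, \tilde L)$. Since $\det(\psi, \tilde \psi)$ is constant on $[0, x_*]$, the analog of $\hat \mu$ for these problems is
$$
\hat \mu_* = \frac{\hat \mu}{(\psi_1 - \psi_2)(x_*) \, (\tilde \psi_1 - \tilde \psi_2)(x_*)}.
$$
By \eqref{nocanc}, \eqref{defm}, and Corollary~\ref{cor:asympt},
$$
|(\psi_1 - \psi_2)(x_*)| \ge c |\psi(x_*)| \ge \frac{c |\psi(0)|}{\| T(x_*, \rho) \|} \ge e^{-x_* \rho - o(\rho)}, \quad \rho \to +\infty,
$$
and similarly for $\tilde \psi$. Hence $\hat \mu_*$ satisfies \eqref{hyp} with $\kappa = x_0 - x_*$. By Lemma~\ref{lem:near0}, $\ga = \tilde \ga$ a.e.\ in a right neighborhood of $x_*$. This contradicts the choice of $x_*$.
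\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glob}]
Let $M \equiv \tilde M$ and, say, $L \le \tilde L$. By Theorem~\ref{thm:loc}, $\ga = \tilde \ga$ a.e.\ on $(0, L)$. So $\psi = \tilde \psi$ on $[0, L]$, and $\tilde \psi_1 \tilde \psi_2$ vanishes at $x = L$. By \eqref{defm}, this is possible only if $L = \tilde L$.

Next, let $y$ be the solution of \eqref{eqv}--\eqref{bc} for which $(y, \ga y')$ equals $(0,1)$ or $(1,0)$ at $x = L$. The characteristic functions $y(0, \la)$ and $(\ga y')(0, \la)$ are entire of order at most $1/2$. By Hadamard's theorem, their zeros determine them up to constant factors. Thus, equality of the two spectra gives $\tilde M = z M$ with a constant $z \ne 0$. Since $zM$ is the Weyl function of $z\ga \in \mathcal A(L)$, the first assertion applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
The mapping $(\ga, 1/\ga) \mapsto M|_{[\la_1, \la_2]} \in C[\la_1, \la_2]$ is continuous on the given compact set. It is injective by analytic continuation and Theorem~\ref{thm:glob}. Hence its inverse is uniformly continuous.
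\end{proof}

\section{Radial admittivities} \label{sec:cald}

In this section, we prove Theorem~\ref{thm:cald}. As in \cite{Syl92, DKN18}, separation of variables gives the values of a Weyl function on a discrete sequence. To pass from this sequence to the whole ray, we use a special case of a theorem of V.~Bernstein (see \cite[Chapter VII]{Lev40}).

\begin{prop}[\cite{Lev40}] \label{prop:Bern}
Let $\Theta$ be an entire function with $\log |\Theta(\rho)| \le a |\Re \rho| + o(|\rho|)$ for some $a > 0$. Let $\{ \rho_i \}$ be a sequence of positive numbers such that $\inf_i (\rho_{i+1} - \rho_i) > 0$ and $\lim i/\rho_i > 0$. Then
$$
\limsup_{i \to \infty} \rho_i^{-1} \log |\Theta(\rho_i)| = \limsup_{\rho \to +\infty} \rho^{-1} \log |\Theta(\rho)|.
$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:cald}]
Write $\sigma$ as a function of the radius $e^{-x}$, and put $\ga(x) := e^{-(d-2)x} \sigma(e^{-x})$. Define $\tilde \ga$ similarly. Both functions take values in one sector $\Gamma \ni 1$ of opening less than $\pi$.

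Let $\mathcal Y$ be a normalized spherical harmonic of degree $k \ge 1$. The solution of the Dirichlet problem with the data $\mathcal Y$ is $U = y(x) \mathcal Y$, where $y$ satisfies \eqref{eqv} on $(0, \infty)$ with $\rho = \rho_k := \sqrt{k(k + d - 2)}$. Green's formula gives
$$
-\bar y(x) \, (\ga y')(x) = \int_{e^{-x} \mathbb B} \sigma |\nabla U|^2 \in \Gamma \setminus \{ 0 \}.
$$
Hence $m^\infty(x) := -\ga y'/(\rho_k y)$ belongs to $K \setminus \{ 0 \}$, and $\mathcal N_\sigma \mathcal Y = \rho_k m^\infty(0) \mathcal Y$. By the hypothesis, the numbers $\mu_k^\infty := (1 + m^\infty(0))^{-1}$ are the same for $\sigma$ and $\tilde \sigma$ when $k$ runs over a set of positive density. Below, $k$ belongs to this set.

Fix $L > 0$ and consider $\ga, \tilde \ga \in \mathcal A(L)$ with the condition $y(L) = 0$. All points of $(0, L]$ are regular, since $w$ is bounded. The proof of Lemma~\ref{lem:easy} uses only the property \eqref{defm} of the two solutions. So it applies to $\psi$ and the normalized solution on the half-line, and it gives $|\mu(\rho_k) - \mu_k^\infty| \le e^{-2L\rho_k + o(\rho_k)}$. The same holds for $\tilde \mu$. Therefore,
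$$
|\hat \mu(\rho_k)| \le e^{-2L\rho_k + o(\rho_k)}.
$$

For the chosen boundary condition, $\psi(0, \rho) = -T(L, \rho)^{-1} (0, 1)^T/\vv_1(L, \rho)$. By \eqref{hatmu}, the function $\Theta(\rho) := \hat \mu(\rho) \vv_1(L, \rho) \tilde \vv_1(L, \rho)$ is therefore entire. Corollary~\ref{cor:asympt} gives $\log |\Theta(\rho)| \le 2L |\Re \rho| + o(|\rho|)$ and $\log |\Theta(\rho_k)| \le o(\rho_k)$. Since $\rho_{k+1} - \rho_k \ge 1$ and $\rho_k/k \to 1$, Proposition~\ref{prop:Bern} shows that $\log |\Theta(\rho)| \le o(\rho)$ as $\rho \to +\infty$.

By Corollary~\ref{cor:asympt} again, $|\vv_1(L, \rho) \tilde \vv_1(L, \rho)| = e^{2L\rho + o(\rho)}$, so \eqref{close2} holds with $x_0 = L$. Theorem~\ref{thm:loc} yields $\ga = \tilde \ga$ a.e.\ on $(0, L)$. Since $L$ is arbitrary, $\sigma = \tilde \sigma$ a.e.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Borg46}
Borg, G. Eine Umkehrung der Sturm-Liouvilleschen Eigenwertaufgabe, Acta Math. 78 (1946), 1--96.

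\bibitem{Mar11}
Marchenko, V.A. Sturm-Liouville Operators and Applications, revised edition, AMS, Providence (2011).

\bibitem{FY01}
Freiling, G.; Yurko, V. Inverse Sturm-Liouville Problems and Their Applications, Nova Science Publishers, Huntington, NY (2001).

\bibitem{BPW02}
Brown, B.M.; Peacock, R.A.; Weikard, R. A local Borg-Marchenko theorem for complex potentials, J. Comput. Appl. Math. 148 (2002), 115--131.

\bibitem{But07}
Buterin, S.A. On inverse spectral problem for non-selfadjoint Sturm-Liouville operator on a finite interval, J. Math. Anal. Appl. 335 (2007), 739--749.

\bibitem{AHM08}
Albeverio, S.; Hryniv, R.; Mykytyuk, Ya. On spectra of non-self-adjoint Sturm-Liouville operators, Selecta Math. 13 (2008), 571--599.

\bibitem{Bond24}
Bondarenko, N.P. Uniform stability of the inverse problem for the non-self-adjoint Sturm-Liouville operator, arXiv preprint (2024).

\bibitem{And88}
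Andersson, L.-E. Inverse eigenvalue problems for a Sturm-Liouville equation in impedance form, Inverse Problems 4 (1988), 929--971.

\bibitem{Yur24}
Yurko, V.A. Global solution of the inverse spectral problem for differential operators on a finite interval with complex weights, arXiv:2402.05697.

\bibitem{Ben03}
Bennewitz, C. A Paley-Wiener theorem with applications to inverse spectral theory, in: Advances in Differential Equations and Mathematical Physics, Contemp. Math. 327, AMS (2003), 21--31.

\bibitem{EGNT13}
Eckhardt, J.; Gesztesy, F.; Nichols, R.; Teschl, G. Inverse spectral theory for Sturm-Liouville operators with distributional potentials, J. Lond. Math. Soc. 88 (2013), 801--828.

\bibitem{Sim99}
Simon, B. A new approach to inverse spectral theory, I. Fundamental formalism, Ann. of Math. 150 (1999), 1029--1057.

\bibitem{GS00}
Gesztesy, F.; Simon, B. On local Borg-Marchenko uniqueness results, Comm. Math. Phys. 211 (2000), 273--287.

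\bibitem{Ben01}
Bennewitz, C. A proof of the local Borg-Marchenko theorem, Comm. Math. Phys. 218 (2001), 131--132.

\bibitem{LW11}
Langer, M.; Woracek, H. A local inverse spectral theorem for Hamiltonian systems, Inverse Problems 27 (2011), 055002.

\bibitem{dB68}
de Branges, L. Hilbert Spaces of Entire Functions, Prentice-Hall, Englewood Cliffs (1968).

\bibitem{AP06}
Astala, K.; P\"aiv\"arinta, L. Calder\'on's inverse conductivity problem in the plane, Ann. of Math. 163 (2006), 265--299.

\bibitem{OAI26}
OpenAI. Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint (2026), github.com/openai/math.

\bibitem{Syl92}
Sylvester, J. A convergent layer stripping algorithm for the radially symmetric impedance tomography problem, Comm. Partial Differential Equations 17 (1992), 1955--1994.

\bibitem{DKN18}
Daud\'e, T.; Kamran, N.; Nicoleau, F. The anisotropic Calder\'on problem for singular metrics of warped product type: the borderline between uniqueness and invisibility, arXiv:1805.05627.

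\bibitem{Fra00}
Francini, E. Recovering a complex coefficient in a planar domain from the Dirichlet-to-Neumann map, Inverse Problems 16 (2000), 107--119.

\bibitem{LTV17}
Lakshtanov, E.; Tejero, J.; Vainberg, B. Uniqueness in the inverse conductivity problem for complex-valued Lipschitz conductivities in the plane, SIAM J. Math. Anal. 49 (2017), 3766--3775.

\bibitem{Az09}
Azarin, V. Growth Theory of Subharmonic Functions, Birkh\"auser, Basel (2009).

\bibitem{Lev96}
Levin, B.Ya. Lectures on Entire Functions, AMS, Providence (1996).

\bibitem{Hor94}
H\"ormander, L. Notions of Convexity, Birkh\"auser, Boston (1994).

\bibitem{BH99}
Bridson, M.R.; Haefliger, A. Metric Spaces of Non-Positive Curvature, Springer, Berlin (1999).

\bibitem{Lev40}
Levinson, N. Gap and Density Theorems, AMS Colloquium Publications 26, New York (1940).

\end{thebibliography}

\end{document}
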